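\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}\newcommand{\bV}{\mathbb V}\newcommand{\bT}{\mathbb T}
\newcommand{\co}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newcommand{\Qb}{\overline{\Q}_p}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
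\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\title{Higher $\cL$-invariants for $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ of weight $0$ over a CM field $F$, Steinberg at a $p$-adic place $w$ and at its conjugate. No self-duality is assumed. By pairing the completed cohomology of $\GL_n$ with the \'etale cohomology of Drinfeld's space, we attach to $\pi$ an $n$-dimensional representation $\bV(\pi)$ of $\Gal_{F_w}$. Suppose that $\pi$ is ordinary and that $[F:\Q]$ is large compared with $n$ and the local degrees at $p$. Under irreducibility and genericity hypotheses, we prove that $\bV(\pi)$ is the restriction of the global Galois representation of $\pi$. Thus the action of $\GL_n(F_w)$ on completed cohomology determines all the Fontaine-Mazur $\cL$-invariants, simple and higher, for a group which has no Shimura variety.
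\end{abstract}
\tableofcontents

\section{Introduction and notation}

The $p$-adic Langlands program predicts that the representation of $\GL_n(L)$ cut out by an automorphic form in completed cohomology remembers the whole local Galois representation. For $n\geq3$, most of the evidence comes from unitary groups, and so concerns conjugate self-dual forms. In this paper we treat $\GL_n$ itself over a CM field, in the Steinberg case of weight $0$.

\subsection*{Fontaine-Mazur $\cL$-invariants}
Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $n\geq2$. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\bA_F)$ of weight $0$, and let $\rho:\Gal_F\to\GL_n(E)$ be its $p$-adic Galois representation (\cite{HLTT}, \cite{Sc1}). Fix a place $w\mid p$ where $\pi$ is Steinberg. Put $L:=F_w$ and $\rho_L:=\rho|_{\Gal_L}$.

Under the hypotheses below, $\rho_L$ is upper triangular with diagonal $(1,\varepsilon^{-1},\dots,\varepsilon^{1-n})$, where $\varepsilon$ is the cyclotomic character (\cite[Cor.~5.5.2]{ACC}). Its isomorphism class depends on continuous parameters which $\pi_w$ does not see, the Fontaine-Mazur $\cL$-invariants. The \emph{simple} ones describe the extensions between adjacent characters. The \emph{higher} ones describe the rest of the matrix.

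\subsection*{Automorphic $\cL$-invariants}
Let $\Omega_n\subset\mathbb P^{n-1}_L$ be Drinfeld's space. Its compactly supported \'etale cohomology is a complex of representations of $\GL_n(L)\times\Gal_L$, built from generalized Steinberg representations. Derived homomorphisms out of this complex give purely local functors $\bV^j_n$, from complexes of $p$-torsion representations of $\GL_n(L)$ to representations of $\Gal_L$ (\S\ref{sec:functor}). We apply them to the completed cohomology complex
\[
\Pi(K^w):=\varinjlim_{K_w}R\Gamma(X_{K^wK_w},E/\co)
\]
of the locally symmetric spaces $X_K$ of $\GL_n/F$. Put $q_0:=[F^+:\Q]\,n(n-1)/2$.

\begin{proposition}[cf.\ Proposition \ref{prop:V}]
The $\pi$-part of $\bV_n^j(\Pi(K^w))$ vanishes for $j<q_0+n-1$. For $j=q_0+n-1$ it is $\bV(\pi)\otimes(\pi^{\infty,w})^{K^w}$, where $\bV(\pi)$ is an $n$-dimensional representation of $\Gal_L$ with diagonal $(1,\varepsilon^{-1},\dots,\varepsilon^{1-n})$.
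\end{proposition}

The extension classes of $\bV(\pi)$ are our automorphic $\cL$-invariants. Their definition does not involve $\rho$.

\subsection*{Local-global compatibility}
Let $\delta$ be the largest local degree of $F^+$ at a place above $p$. Recall that $\overline\rho$ is \emph{decomposed generic} if there is a prime $\ell_0\neq p$, totally split in $F$, such that at each place above $\ell_0$ the representation $\overline\rho$ is unramified and no two Frobenius eigenvalues have ratio $\ell_0$.

\begin{theorem}[cf.\ Theorem \ref{thm:main}]\label{thm:intro}
Let $p\geq5$, and assume the following.
\begin{itemize}
\item[(H1)] $F$ contains two distinct imaginary quadratic fields, $p$ splits in one of them, and $[F^+:\Q]>8n+4\delta$.
\item[(H2)] $\pi$ is ordinary at every place above $p$, and $\pi_w$, $\pi_{w^c}$ are Steinberg.
\item[(H3)] $\overline\rho$ is absolutely irreducible and decomposed generic, and $\rho$ is absolutely irreducible on every open subgroup.
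\end{itemize}
Then $\bV(\pi)\cong\rho_L$.
\end{theorem}

Hypothesis (H2) holds if $\pi$ is Steinberg at all places above $p$. The theorem is an analogue of the \v Cerednik-Drinfeld theorem in which the uniformized variety does not exist.

Choose $K^w$ with $(\pi^{\infty,w})^{K^w}\neq0$. Choose finitely many integral spherical Hecke operators which kill $\pi$, and whose only common zero in $\bigoplus_j\bV_n^j(\Pi(K^w))$ is the eigensystem of $\pi$. Their Koszul complex on $\Pi(K^w)$ is a derived $\pi$-eigenspace, which we denote by $\widehat\Pi(\pi)$.

\begin{corollary}\label{cor:intro}
Under the same hypotheses, the first non-zero $\bV_n^j(\widehat\Pi(\pi))$ is a direct sum of copies of $\rho_L$. Hence the complex $\widehat\Pi(\pi)$ of $\GL_n(L)$-representations determines $\rho_L$, and with it all the Fontaine-Mazur $\cL$-invariants.
\end{corollary}

For definite unitary groups, Ding \cite{Di} found the simple $\cL$-invariants in completed cohomology, and Breuil and Ding \cite{BD} found the higher ones for $\GL_3(\Q_p)$. Schraen \cite{Sr} proposed to encode higher $\cL$-invariants by the de Rham complex of Drinfeld's space; see \cite{Qi}, \cite{He} for general $n$. Our functor is modelled on Scholze's \cite{Sc2}, whose local-global compatibility (see also \cite{LQ}) relies on the $p$-adic uniformization of a Shimura variety.

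Without self-duality, automorphic $\cL$-invariants were defined by Gehrmann \cite{Ge}, following Darmon \cite{Da}. The comparisons with the Galois side in \cite{GR} and \cite{BGW} concern simple $\cL$-invariants and use eigenvarieties; \cite{BGW} relies on the non-abelian Leopoldt conjecture. For $\GL_2(\Q_p)$, compatibility with the $p$-adic local Langlands correspondence over CM fields is studied in \cite{Iv}. We know of no earlier comparison of higher $\cL$-invariants without self-duality.

The theorem has limits. It covers only weight $0$. The degree condition excludes small fields, such as imaginary quadratic ones. It can be met by solvable base change, but we do not prove that $\bV(\pi)$ is compatible with base change. We also do not prove the converse to Corollary \ref{cor:intro}, that $\rho_L$ determines the eigenspace.

\subsection*{Sketch of the proof}
The cohomology of $\GL_n/F$ occurs in the boundary of the Shimura variety of $U(n,n)$. Drinfeld's space, however, is related to global Galois representations only through \emph{definite} unitary groups, which have no boundary. We connect the two as follows.

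Apply the functor for $\GL_{2n}(L)$ to the Hida family of $U(n,n)$ at the other $p$-adic places. This gives complexes $\bH_\partial\to\bH\to\bH_c$ over weight space, with an action of $\Gal_L$. The representation $\bV(\pi)$ occurs in $\bH_\partial$ at an Eisenstein point $x$. The degree shifting of \cite{ACC} places it slightly below the middle degree.

At an auxiliary prime $\ell$, the Tate cycles of Xiao and Zhu \cite{XZ1} give maps between the completed cohomology of $U(n,n)$ and $p$-adic forms on a definite group. They see only one Frobenius eigenspace. But we can let $\ell$ vary, and we find that $\bH$ is a direct summand of definite families near every point with maximal monodromy. There $p$-adic uniformization extends the action of inertia to an action of $\Gal_F$ (Proposition \ref{prop:transfer}).

The point $x$ does not have maximal monodromy. However, the locus where the monodromy is not maximal has large codimension at $x$, by Sen's theorem and Waldschmidt's bound on the $p$-adic rank of units (Proposition \ref{prop:small}). Let $U$ be its complement. By the vanishing theorem of Caraiani and Scholze and a depth argument, the boundary homology at $x$ is a higher \emph{coherent} cohomology group of $U$. It therefore inherits the action of $\Gal_F$, and this identifies $\bV(\pi)$ with $\rho_L$. The smallness of the boundary in weight space is also used, for a different purpose, in \cite{Mc}.

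\subsection{Notation}
Fix $\Qb\cong\mathbb C$. The coefficient field $E/\Q_p$ is finite and is enlarged when necessary. It has integers $\co$, uniformizer $\varpi$ and residue field $k_E$. Galois representations are normalized as in \cite{ACC}, and $I_L\subset\Gal_L$ is the inertia group. We put
\[
N:=2n,\quad f:=[F^+:\Q],\quad d:=n^2f,\quad h:=(f-1)/2-\delta,\quad \rho':=\rho^{c,\vee}\varepsilon^{1-N}.
\]
By (H1), $f$ is even and $h\geq2N+\delta$.

Let $F_0\subset F$ be an imaginary quadratic field in which $p$ splits, and let $\mathfrak p$ be its prime below $w$. Let $F'$ be the Galois closure of $F/F_0$, and put $\Sigma:=\Hom_{F_0}(F,F')$. An embedding $F'\to\Qb$ above $\mathfrak p$ identifies $\Sigma$ with $\Hom(F^+,\Qb)$. Let $v$ be the place of $F^+$ below $w$, let $Q$ be the set of the other places of $F^+$ above $p$, and let $\Sigma_Q\subset\Sigma$ be the set of embeddings inducing a place of $Q$.

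Complexes of smooth representations are bounded below and are taken in the derived category. Induction is unnormalized. For an $\co$-module $M$ put $V_pM:=\Hom(E/\co,M)[1/p]$. This functor is exact on cofinitely generated modules. Operators act on Pontryagin duals by transposition, and we use the results of \S\ref{sec:galois} for both left and right modules. A \emph{Cayley-Hamilton module} for a determinant $D$ (in the sense of \cite{Ch}) is a module over the Cayley-Hamilton quotient of the group algebra.

\section{Automorphic $\cL$-invariants}
In this section we define $\bV(\pi)$, and show that it can also be computed on $\GL_N(L)$ after parabolic induction.

\subsection{Preliminaries}
Let $m\geq2$ and $G_m^0:=\{g\in\GL_m(L):\det g\in\co_L^\times\}$. For $0\leq i<m$, let $P_i$ be the upper triangular parabolic subgroup with Levi $\GL_{m-i}\times\GL_1^i$. For a ring $A$ put
\[
\Sp_i^m(A):=C^\infty(\GL_m(L)/P_i,A)\Big/\sum_{P'\supsetneq P_i}C^\infty(\GL_m(L)/P',A).
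\]
So $\Sp_0^m$ is trivial and $\Sp^m_{m-1}=\St$. We use three facts.
\begin{itemize}
\item[(S1)] As a $G^0_m$-representation, $\Sp^m_i(\co)$ has a finite resolution by finite sums of representations compactly induced from finitely generated $\co$-modules on compact open subgroups (\cite[\S6]{SS}; cf.\ \cite{Ge}).
\item[(S2)] $\Sp_i^m(k_E)$ is absolutely irreducible and has multiplicity one in the smooth functions on the full flag variety (\cite{GK}).
\item[(S3)] $\Ext^a_{G_m^0}(\Sp^m_i(E),\St(E))$ is zero for $a\neq m-1-i$. For $a=m-1-i$ it is a line on which $\GL_m(L)$ acts trivially (\cite{Dat}, \cite{Or}).
\end{itemize}

Let $\Omega_m$ be the space of lines in $L^m$ which lie in no $L$-rational hyperplane. Put
\[
\cK_{m,r}:=R\Gamma_c(\Omega_{m,\mathbb C_p},\co/\varpi^r)(m-1)[2m-2].
\]
This is an inverse system of complexes of smooth $\GL_m(L)\times\Gal_L$-representations.

\begin{theorem}[{\cite[Thm.~1.2]{CDHN}}]\label{thm:CDHN}
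We have $H^{-i}(\cK_{m,r})\cong\Sp_i^m(\co/\varpi^r)(i)$ for $0\leq i<m$, compatibly in $r$. The other cohomology groups vanish.
\end{theorem}

The proof in \emph{loc.\ cit.}\ resolves the boundary of $\Omega_m$ by $L$-rational linear subspaces, so it is equivariant for all of $\Gal_L$.

\subsection{A local functor}\label{sec:functor}
For a complex $\Pi$ of smooth $\co$-torsion representations of $G_m^0$, put
\[
\bD_m(\Pi):=\varinjlim_r\RHom_{\co[G^0_m]}(\cK_{m,r},\Pi),\qquad \bV_m^j(\Pi):=V_pH^j\bD_m(\Pi).
\]
These carry an action of $\Gal_L$ which commutes with all endomorphisms of $\Pi$.

\begin{lemma}\label{lem:D}
(1) $\bD_m(\Pi)$ has an increasing filtration with graded pieces
\[
\RHom_{G_m^0}(\Sp_i^m(\co),\Pi)(-i)[-i],\qquad 0\leq i<m.
\]
In particular, if $\Pi$ lies in degrees $\geq a$, so does $\bD_m(\Pi)$.

(2) Let $\Pi$ be a complex over $k_E$. Suppose that $\RHom_{k_E[K]}(V,\Pi)$ lies in degrees $\leq b$ for all compact open $K$ and all finite dimensional smooth $V$. Then $\bD_m(\Pi)$ lies in degrees $\leq b+2m-2$.

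(3) If $\Gamma\subset G_m^0$ is a torsion-free cocompact lattice, then
\[
\bD_m\big(C^\infty(\Gamma\backslash G_m^0,E/\co)\big)\cong R\Gamma\big((\Gamma\backslash\Omega_m)_{\mathbb C_p},E/\co\big).
\]

(4) Let $C$ be a smooth complex over $\co$. Suppose that $\RHom_K(V,C)$ is perfect for all compact open $K$ and all smooth $V$ finitely generated over $\co$. Then $\bV_m^j(C\otimes^LE/\co)$ has a filtration with graded pieces $\Ext^{j-i}_{G_m^0}(\Sp_i^m(E),C\otimes E)(-i)$.
\end{lemma}
\begin{proof}
By (S1), $\RHom(\Sp_i^m(\co),-)$ commutes with uniformly bounded below filtered colimits. Its value on $\Pi$ therefore has torsion cohomology, and equals $\varinjlim_r\RHom(\Sp_i^m(\co/\varpi^r),\Pi)$. Now (1) follows from Theorem \ref{thm:CDHN}.

In (2), the minimal injective resolution of $\Pi|_K$ stops in degree $b$, so the bound holds for every smooth $V$. Tensor $\Sp_i^m(k_E)$ with the chain complex of the building, which has length $m-1$, and apply (1).

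For (3), the $\Gamma$-homology of $R\Gamma_c(\Omega_m)$ is the cohomology of the smooth proper variety $\Gamma\backslash\Omega_m$. Apply Shapiro's lemma and Poincar\'e duality on this variety.

In (4), $\RHom(\Sp_i^m(\co),C)$ is perfect by (S1), and its formation commutes with $\otimes E$ and $\otimes^LE/\co$. The spectral sequence from (1) degenerates after applying $V_p$, since the Tate twists are distinct.
\end{proof}

Let $X_K:=\GL_n(F)\backslash\GL_n(\bA_F)/KK_\infty\mathbb R_{>0}$, a manifold of dimension $d-1$. The level away from $p$ is always neat. The \emph{$\pi$-part} of a Hecke module is its generalized eigenspace for the spherical eigenvalues of $\pi$. We will use the following remark twice.
\begin{itemize}
\item[(C)] The centre of $\GL_n(\bA_F^\infty)$ acts on completed cohomology through a profinite id\`ele class group, in which the central spherical Hecke operators are dense. So the only central character which occurs in a $\pi$-part is that of $\pi$, and it has finite order.
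\end{itemize}

\begin{proposition}\label{prop:V}
The $\pi$-part of $\varinjlim_{K^w}\bV^j_n(\Pi(K^w))$ vanishes for $j<q_0+n-1$. For $j=q_0+n-1$ it is $\bV(\pi)\otimes\pi^{\infty,w}$, where $\bV(\pi)$ is an upper triangular representation of $\Gal_L$ with diagonal $(1,\varepsilon^{-1},\dots,\varepsilon^{1-n})$.
\end{proposition}
\begin{proof}
The $\pi$-part of $\varinjlim_KH^q(X_K,E)$ is cuspidal and is a multiple of $\pi^\infty$. It is zero for $q<q_0$ and has multiplicity one for $q=q_0$ (see \cite[Thm.~2.4.10]{ACC} and its proof). Lemma \ref{lem:D}(4) and (S3) give the vanishing, and show that the graded pieces in degree $q_0+n-1$ are $\pi^{\infty,w}(-i)$. The eigenspaces of an element $\gamma\in I_L$ with $\varepsilon(\gamma)$ of infinite order split the filtration as a $\GL_n(\bA_F^{\infty,w})$-representation. So the space is $\pi^{\infty,w}$-isotypic.
\end{proof}

\subsection{Parabolic induction}
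Let $P=MU_P\subset\GL_N(L)$ be the upper triangular parabolic subgroup of type $(n,n)$. Put $M^0:=M\cap G_N^0$. We let $P$ act on $\Omega_n$ and $\Sp_i^n$ through its lower block. For $i<n$, restriction of functions gives a $P$-equivariant surjection $\mathrm{res}:\Sp_i^N\to\Sp_i^n$.

The last $n$ coordinates define a $P$-equivariant map $\Omega_N\to\Omega_n$, which makes $\Omega_N$ an open subspace of a vector bundle of rank $n$ over $\Omega_n$. Extension by zero and the projective bundle formula give a $P\times\Gal_L$-equivariant trace map $\cK_{N,r}\to\cK_{n,r}$.

\begin{lemma}\label{lem:trace}
For $i<n$, the trace map induces on $H^{-i}$ a unit multiple of $\mathrm{res}$.
\end{lemma}
\begin{proof}
By Frobenius reciprocity and (S2), $\Hom_P(\Sp_i^N(k_E),\Sp_i^n(k_E))$ has dimension at most one. By d\'evissage, the same module over $\co/\varpi^r$ is generated by $\mathrm{res}$. So it suffices to show that the trace is non-zero modulo $\varpi$.

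Consider a product of thin open annuli in the coordinates $t_j=z_j/z_N$, on which the $|z_j|$ are pairwise distinct modulo $|L^\times|$. It is contained in $\Omega_N$. Each annulus has a class in $H^1_c$, coming from its interval of radii, whose product with the Kummer class of $t_j$ is the class of a point up to sign. Let $\alpha$ be the external product of these classes for $N-i\leq j<N$, and of point classes for the other $j$. The product $\eta$ of the Kummer classes of $t_{N-i},\dots,t_{N-1}$ comes from $\Omega_n$, and $\eta\cup\alpha$ is the class of a point up to sign. By the projection formula, the trace of $\alpha$ is non-zero.
\end{proof}

As in \cite[\S2.2]{ACC}, identify the lower block of $M$ with $\GL_n(F_w)$, and the upper block with $\GL_n(F_{w^c})$ by the inverse transpose along the antidiagonal. Then
\[
B:=\varinjlim_{K_wK_{w^c}}R\Gamma(X_K,E/\co)
\]
is a complex of representations of $M$. Put $q_1:=q_0+2n-2$.

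\begin{proposition}\label{prop:ind}
Suppose that $\pi_w$ and $\pi_{w^c}$ are Steinberg. The $\pi$-part of $\bV_N^j(\Ind_P^{\GL_N}B)$ vanishes for $j<q_1$. For $j=q_1$ it is $\bV(\pi)\otimes(\pi^{\infty,w,w^c})^{K^{w,w^c}}$.
\end{proposition}
\begin{proof}
The trace map, inflation and Frobenius reciprocity give a $\Gal_L$-equivariant map
\begin{equation}\label{eq:comp}
\varinjlim_r\RHom_{M^0}(\cK_{n,r},B)\longrightarrow\bD_N(\Ind_P^{\GL_N}B).
\end{equation}
We claim that it is an isomorphism on the $\pi$-parts of $V_pH^*$.

Let $B_E$ be the analogue of $B$ with coefficients in $E$. On a compact open subgroup, $\Ind B$ is a finite sum of inductions from compact open subgroups $K_P$ of $P$. The groups $V_pH^*(K_P,B)$ are computed from the cohomology of $X_K$ with coefficients in $\wedge^a_{\Q_p}(\mathrm{Lie}\,U_P)^\vee$. By (C), only $a=0$ contributes to the $\pi$-part. So by (S1), the $\pi$-parts of the graded pieces of the target of (\ref{eq:comp}) are computed by
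\[
\RHom_{G_N^0}(\Sp_i^N(E),\Ind B_E)=\RHom_{M^0}(\Sp_i^N(E)_{U_P},B_E).
\]

Let $z=\mathrm{diag}(p1_n,p^{-1}1_n)$, a central element of $M^0$. It acts trivially on the $\pi$-part of $H^*(B_E)$. By the geometric lemma, the part of the Jacquet module of $C^\infty(\GL_N(L)/P',E)$ where $z$ has eigenvalue $1$ is the space of functions on the closed $P$-orbit. By exactness, the corresponding part of $\Sp_i^N(E)_{U_P}$ is zero for $i\geq n$, and $\mathrm{res}$ maps it isomorphically to $\Sp_i^n(E)$ for $i<n$. Lemma \ref{lem:trace} now gives the claim.

The source of (\ref{eq:comp}) is obtained from $\bD_n(B)$ by taking derived invariants first under $G_n^0$ in the upper block, then under $M^0/(G_n^0\times G_n^0)\cong\Z$. The first step is computed by a finite complex of parahoric invariants. By Proposition \ref{prop:V} and (S3), its $\pi$-part starts in degree $q_1$, with
\[
\Ext^{n-1}_{G_n^0}(E,\St)\otimes\bV(\pi)\otimes(\pi^{\infty,w,w^c})^{K^{w,w^c}}.
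\]
By (S3), $\Z$ acts trivially on the graded pieces of this space. It commutes with $\Gal_L$, so it acts trivially on the whole space.
\end{proof}

\section{Galois representations}\label{sec:galois}

\subsection{Congruence relations}
The first lemma is a variant of results of \cite{BLR} and \cite{Ne}. Call an $N$-dimensional representation over a field of characteristic $0$ \emph{large} if the Zariski closure of its image contains $\SL_N$.

\begin{lemma}\label{lem:typic}
Let $A$ be a finite local algebra over an algebraically closed field $k$ of characteristic $0$. Let $r:\Gamma\to\GL_N(A)$ be a representation of a group, with large reduction $\overline r$. Let $M$ be a finite $A[\Gamma]$-module on which each $g\in\Gamma$ satisfies the characteristic polynomial of $r(g)$. Then $M\cong r\otimes_AM_0$ for an $A$-module $M_0$.

If moreover $I\subset\Gamma$ is a subgroup with $\End_I(\overline r)=k$, then every $A[I]$-linear map between two such modules is $\Gamma$-equivariant.
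\end{lemma}
\begin{proof}
Let $H$ be the Zariski closure of $\Gamma$ in the $k$-group $\GL_N(A)\times\mathrm{Aut}_A(M)$. The polynomial relation holds on $H$. A Levi subgroup of $H^0$ contains a copy of $\SL_N$, which we may assume acts in the standard way on $A^N$. Its weights on $M$ are among the standard weights, so $M=A^N\otimes_AM_0$ as an $\SL_N$-module.

Let $H'\subset H$ be the closed subgroup of those $g$ which act as $r(g)\otimes1$. It contains $\SL_N$. It also contains every $g$ centralizing the diagonal torus, as one sees by applying the relation to $gt$ for generic $t$ in that torus. The $\SL_N$-module $\mathrm{Lie}\,H$ is a sum of trivial and adjoint representations, so it is generated by its zero weight space. Hence $H'\supset H^0$.

For any $g\in H$, the operator $(r(g)\otimes1)^{-1}g$ now commutes with $\SL_N$. This defines a representation of $\pi_0(H)$ on $M_0$. An eigenvalue $\zeta$ of $g$ in this representation preserves the spectrum of $\overline r(gs)$ under multiplication, for all $s\in\SL_N$. So $\zeta=1$, and $H'=H$.

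The last assertion holds because $H^0(I,\mathrm{ad}^0r\otimes_AM_1)=0$ for every finite $A$-module $M_1$, by d\'evissage.
\end{proof}

\begin{lemma}\label{lem:extract}
Assume (H2) and (H3). Let $M$ be a finite dimensional Cayley-Hamilton $E[\Gal_F]$-module for $\rho\oplus\rho'$. If $\bV(\pi)|_{I_L}$ is a direct summand of $M|_{I_L}$, then $\bV(\pi)\cong\rho_L$.
\end{lemma}
\begin{proof}
By \cite[Cor.~5.5.2]{ACC} at $w$ and $w^c$, the diagonal characters on $\Gal_L$ are $\varepsilon^{-i}$, with $0\leq i<n$ for $\rho$ and $n\leq i<N$ for $\rho'$. Let $\mathcal E$ be the Cayley-Hamilton algebra, and take $\gamma\in I_L$ with $\varepsilon(\gamma)$ of infinite order. The projector onto the first $n$ eigenvalues of $\gamma$ is an idempotent $e\in\mathcal E$ which is a polynomial in $\gamma$.

By \cite[Thm.~1.4.4]{BC}, $\rho$ induces $e\mathcal Ee\cong M_n(E)$. So $eM$, with $g\in I_L$ acting by $ege$, is a multiple of $\rho|_{I_L}$. Since $e$ is the identity on $\bV(\pi)$ and preserves its complement, $\bV(\pi)|_{I_L}$ is a direct summand of $eM$. Both $\bV(\pi)$ and $\rho$ contain each $\varepsilon^{-i}$, $0\leq i<n$, exactly once. By Krull-Schmidt they are isomorphic on $I_L$.

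An $I_L$-equivariant map between them commutes with $\gamma$, so it is determined by its effect on the graded pieces. Conjugation by $\Gal_L$ does not change this effect. Hence the map is $\Gal_L$-equivariant.
\end{proof}

Let $r:\Gal_F\to\GL_N(\Qb)$ be a representation, and let $r^\tau$ $(\tau\in\Sigma)$ be its conjugates, restricted to $\Gal_{F'}$. We call $r$ \emph{full} if $(r^\tau)_\tau:\Gal_{F'}\to\PGL_N^\Sigma$ has Zariski dense image.

\begin{lemma}\label{lem:eigen}
Let $r$ be full, let $\chi$ be a character of $\Gal_{F'}$, and put $V_r:=\chi\otimes\bigotimes_\tau\wedge^nr^\tau$. Let $W\neq0$ be a finite dimensional representation of $\Gal_{F'}$ on which each $g$ satisfies its characteristic polynomial on $V_r$. Then for all $g$ in a subgroup of finite index, $g$ has the same set of eigenvalues on $W$ as on $V_r$.
\end{lemma}
\begin{proof}
Let $H$ be the Zariski closure of $\Gal_{F'}$ in $\mathbb G_m\times\GL_N^\Sigma\times\GL(W)$. The weights of $H^0$ on $W$ are among its weights on $V_r$. The Weyl group of $H^0$ surjects onto that of $\PGL_N^\Sigma$, so it permutes the weights of $V_r$ transitively. Thus the two sets of weights agree, which gives the assertion for $g\in H^0$.
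\end{proof}

\subsection{Representations with small monodromy}
Assume (H1)--(H3), and that $\overline\rho\not\cong\overline\rho'$. Let $S$ be a finite set of primes outside which $\rho$ is unramified. Let $Z$ be the group of elements with trivial $v$-component in the closure of $\co_{F^+}^\times$ in $(\co_{F^+}\otimes\Z_p)^\times$. By Waldschmidt's theorem \cite{Wa}, this closure has dimension at least $(f-1)/2$. Hence $\dim Z\geq h$.

We regard the Sen weights of an $N$-dimensional representation of $\Gal_F$ at the embeddings in $\Sigma_Q$, in any order, as a point of $(\bA^N)^{\Sigma_Q}$.

\begin{proposition}\label{prop:small}
There are finitely many $g_j\in\Gal_F$ with $\tr(\rho\oplus\rho')(g_j)\neq0$, and countably many affine subspaces of codimension $\geq h$ in $(\bA^N)^{\Sigma_Q}$, with the following property. Let $r$ be a continuous semisimple representation, unramified outside $S$, with $r\cong r^{c,\vee}\varepsilon^{1-N}$ and $\overline r^{\rm ss}=\overline\rho\oplus\overline\rho'$. If $\tr r(g_j)\neq0$ for all $j$ and $r$ is not full, then its Sen weights lie in one of these subspaces.
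\end{proposition}
\begin{proof}
There are finitely many non-trivial extensions $F_j/F$ of degree at most $N$ which are unramified outside $S$. For each of them, some coset of an open normal subgroup of $\Gal_F$ acts without fixed points on $\Gal_F/\Gal_{F_j}$. Any representation induced from $F_j$ has trace zero on this coset. On every open subgroup, $\rho$ and $\rho'$ are irreducible and have different determinants. So the coset spans $M_n\times M_n$ under $\rho\oplus\rho'$, and it contains an element $g_j$ of non-zero trace. With this choice, an irreducible $r$ as in the statement is not induced. There are three cases.

(a) \emph{$r$ is reducible.} The residual representation forces $r=r_1\oplus r_1^{c,\vee}\varepsilon^{1-N}$, with $r_1$ of dimension $n$. By class field theory, $\det r_1$ has finite order on $Z$. Its weight on $(\co_{F^+}\otimes\Z_p)^\times$ at $\tau\in\Sigma_Q$ is, up to a constant, the sum of $n$ of the $\tau$-weights of $r$ minus the sum of the other $n$. Vanishing on $\mathrm{Lie}\,Z$ imposes $\dim Z\geq h$ independent conditions.

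(b) \emph{$r$ is irreducible but not large.} Let $H$ be the Zariski closure of its image. As $r$ is not induced, it is isotypic on $H^0$. If $H^0$ had rank $N$, it would then act irreducibly, and so be $\GL_N$. Hence some non-trivial character of a maximal torus of $\GL_N$ vanishes on a maximal torus of $H^0$. By Sen's theorem \cite{Sen}, the Sen operators lie in $\mathrm{Lie}\,H$. So the $\tau$-weights satisfy a non-trivial integral linear relation for each $\tau\in\Sigma_Q$. This gives $|\Sigma_Q|\geq h$ conditions.

(c) \emph{$r$ is large but not full.} By Goursat's lemma, the Lie algebra of the closure of the image in $\PGL_N^\Sigma$ is a product of twisted diagonals, indexed by a partition of $\Sigma$. The partition is stable under $\Gal(F'/F_0)$, which is transitive on $\Sigma$. So all its parts have at least two elements. Within a part, the Sen weights agree up to translation, sign and order. This gives at least $|\Sigma_Q|-f/2\geq h$ conditions.
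\end{proof}

\section{Local-global compatibility}
In this section we assume (H1)--(H3) and prove Theorem \ref{thm:intro}.

Twisting $\pi$ by a finite order character which is trivial above $p$ changes neither $\bV(\pi)$ nor $\rho_L$. Choose the generic prime $\ell_0$ so that $\pi$ is unramified above it. By prescribing suitable unramified components of the character above $\ell_0$, we may assume that $\overline\rho\not\cong\overline\rho'$, and that $\overline\rho\oplus\overline\rho'$ is decomposed generic at $\ell_0$.

\subsection{The quasi-split unitary group}
Let $\bG/\Q$ be the quasi-split unitary similitude group in $N$ variables for $F/F^+$, and let $\wt G=U(n,n)$ be its unitary group. The places above $\mathfrak p$ give
\[
\bG(\Q_p)=\Q_p^\times\times\wt G(\Q_p),\qquad\wt G(\Q_p)=\GL_N(L)\times\prod_{v'\in Q}\GL_N(F^+_{v'}).
\]
Fix a deep enough principal level $K^p$, hyperspecial at $\ell_0$. Let $S$ contain $2$, $p$, and the primes where $F$, $\pi$ or $K^p$ is ramified. We only use levels $K=K^p\Z_p^\times K_p$. The Shimura variety $\Sh_K$ has dimension $d$, and its complex points form a finite disjoint union of locally symmetric spaces of $\wt G$.

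Let $\mathfrak m$ be the maximal ideal of the spherical Hecke algebra of $\GL_n$ given by $\pi$. Let $\wt{\mathfrak m}$ be its pullback to $\wt G$ by the unnormalized Satake map. It corresponds to $\overline\rho\oplus\overline\rho'$. Define $\wt\Pi_c\to\wt\Pi\to\wt\Pi_\partial$ as the limits over $K_p$ of the compactly supported, usual and boundary cohomology complexes of $\Sh_K$ with coefficients in $E/\co$, localized at $\wt{\mathfrak m}$. We recall two results.
\begin{itemize}
\item[(V)] After localization at $\wt{\mathfrak m}$, $H^j(\Sh_K,k_E)=0$ for $j<d$ and $H_c^j(\Sh_K,k_E)=0$ for $j>d$ (\cite{CS}, \cite[Thm.~1.3]{Ko}). By Hochschild-Serre, the same holds with coefficients in any finite smooth $K_p$-module.
\item[(B)] Only the Siegel parabolic contributes to $\wt\Pi_\partial$. Thus $H^j(\wt\Pi_\partial)$ is a direct summand of a finite sum of parabolic inductions of degree $j$ completed cohomology groups of $\GL_n/F$. Moreover $\wt\Pi_\partial$ has $\Ind\Pi_{\mathfrak m}$ as a Hecke-equivariant direct summand, where $\Pi_{\mathfrak m}$ is the localized complex of $\GL_n/F$ completed at all places above $p$ (\cite[Thms.~2.4.2, 5.4.1]{ACC} and their proofs).
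\end{itemize}

Let $T$ be the diagonal torus of $\prod_Q\GL_N$. Let $T^1\subset T$ be a deep enough principal congruence subgroup, and put $\Lambda:=\co[[T^1]]$, a regular local ring. Let $\Ord$ be the derived functor of Borel-ordinary parts at $Q$, as in \cite[\S5.2]{ACC}. Its derived $T^1$-invariants are the ordinary part of the cohomology at a finite level. It commutes with $\bD_N$. For a complex $\Pi$ of $\wt G(\Q_p)$-representations, let $\bH(\Pi)$ be the Pontryagin dual of $\bD_N(\Ord\Pi)$, indexed homologically. We obtain an exact triangle
\[
\bH_\partial\longrightarrow\bH\longrightarrow\bH_c
\]
from $\wt\Pi_\partial$, $\wt\Pi$ and $\wt\Pi_c$.

We also need the Bruhat filtration of \cite[\S5.3]{ACC}. It is functorial, so it respects the action at $v$. Let $\theta$ be the half sum of the positive roots of $\GL_N$. Let $\theta_*$ be obtained from $\theta$ by exchanging its two blocks, so that the first block of $\theta_*$ consists of the $n$ smallest entries.
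\begin{itemize}
\item[(O)] For a complex $C$ of representations of the Siegel Levi at $Q$, the complex $\Ord(\Ind C)$ has a filtration with graded pieces $\Ord(C)^u\otimes\chi_u[-s(u)]$. Here $u=(u_{v'})_{v'\in Q}$ runs through the minimal length coset representatives for the Levi, and $t\in T$ acts on $\Ord(C)^u$ through $utu^{-1}$. The character $\chi_u$ is algebraic on $T^1$, of weight $u^{-1}\theta_*-\theta$, and
\[
s(u)=\sum_{v'\in Q}[F^+_{v'}:\Q_p]\,\big(n^2-\mathrm{length}(u_{v'})\big).
\]
\end{itemize}

Let $R$ be the universal ring for determinants $D$ of $\Gal_F$ lifting $\overline\rho\oplus\overline\rho'$, unramified outside $S$, with $D=D^{c,\vee}\varepsilon^{1-N}$. Let $\cT$ be the algebra of spherical Hecke operators of $\wt G$ at the places outside $S$ which split in $F$. The characteristic polynomials of Frobenius give a map $\cT\to R$ with dense image. Put $\cT_\Lambda:=\cT\otimes_\co\Lambda\otimes_{\co[T^1]}\co[T]$. Let $\bT$ be its image in $\End(H_*(\bH))$.

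\begin{lemma}\label{lem:basic}
(1) $\wt\Pi=\wt H[-d]$, where $\wt H$ is a quotient of $\varinjlim H^d_c(\Sh_K,E)_{\wt{\mathfrak m}}$. The action of $\cT$ on $\wt H$ extends continuously to $R$.

(2) The complexes $\bH_\partial$, $\bH$, $\bH_c$ are perfect over $\Lambda$. We have $H_j(\bH)=0$ for $j<d$. The complex $\bH_c$ is represented by finite free modules in degrees $\leq d+2N-2$.

(3) $\bH_\partial[1/p]$ is supported on a closed subset $Y\subset\Spec\Lambda[1/p]$ of codimension $\geq h$.

(4) The set $Y$ can be chosen with the following property. Let $y$ be a closed point of $\Spec\bT[1/p]$ not above $Y$, and let $r_y$ be its semisimple Galois representation. Then the Sen weights of $r_y$ at $\Sigma_Q$ are obtained from the derivative of the character $y|_{T^1}$ by a fixed affine isomorphism.
\end{lemma}
\begin{proof}
(1) By (B), $\wt\Pi_\partial$ lies in degrees $\leq d-1$. With (V), this shows that $\wt\Pi$ is concentrated in degree $d$, and that $H^d(\wt\Pi_c)$ surjects onto $\wt H$. Also $H_c^d(\Sh_K,E)_{\wt{\mathfrak m}}$ surjects onto $H_c^d(\Sh_K,E/\co)_{\wt{\mathfrak m}}$, by (V). So $\wt H$ is even a quotient of the interior cohomology. On the latter, $\cT$ acts semisimply, and its eigensystems have Galois determinants (\cite{Sc1}, \cite[\S5]{NT}). These glue by \cite{Ch}.

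(2) Finite generation follows from (S1) and the finiteness of Hida families. The bounds follow from (V) and Lemma \ref{lem:D}(1),(2), the latter applied to compute $\bH_c\otimes^L_\Lambda k_E$. In particular $\bT$ is finite over $\Lambda$, so it contains the image of $R$.

(3) An open subgroup $Z'\subset Z$, viewed in the centre of the Levi, acts trivially on the completed cohomology groups in (B). By (O), we can take for $Y$ the union over $u$ of the loci where $u^{-1}Z'u$ acts by $\chi_u$. This set also supports the ordinary boundary homology at every finite level at $v$.

(4) By (S1), $y$ lies in the support of the Hida family of $\Sh_K$ at some finite level at $v$. Outside $Y$ this family has no boundary, so by (V) it is locally free over $\Lambda[1/p]$. Thus $y$ lies on a component which dominates weight space. On such a component, the cuspidal points of regular weight are Zariski dense. At these points, the restriction of $D$ to each place of $Q$ is the sum of the $N$ usual characters attached to the action of $T$ (cf.\ \cite[\S5.4]{ACC}). This identity extends to $y$.
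\end{proof}

\begin{lemma}\label{lem:boundary}
There are a homomorphism $x:\cT_\Lambda\to E$ with associated Galois representation $\rho\oplus\rho'$, and an integer $k$ with $d-1-\delta\leq k\leq d-2$, such that $\bV(\pi)$ is a $\Gal_L$-equivariant direct summand of $\Hom_{\cT_\Lambda}(H_k(\bH_\partial),x)$.
\end{lemma}
\begin{proof}
The values $s(u)$ run from $0$ to $n^2|\Sigma_Q|$ in steps of at most $\delta$. By (H1),
\[
\delta\leq d-2-q_1=\tfrac{n(n+1)}2f-2n\leq\tfrac34n^2f\leq n^2|\Sigma_Q|.
\]
So we can choose $u$ such that $k:=q_1+s(u)$ lies in the required interval.

Let $\xi$ be the character of $T$ on the ordinary vectors of $\pi$ at $Q$. We may assume that it is trivial on $T^1$. Let $x$ be given by the Satake transform of the eigenvalues of $\pi$, and by the character $\xi^u\chi_u$. Complete $\bH_\partial[1/p]$ at $x$. Inside the summand coming from $\Ind\Pi_{\mathfrak m}$, let $\mathbf C$ be the direct summand cut out by the spherical eigenvalues of $\pi$ on $\GL_n$.

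We claim that only the piece $u$ of (O) contributes to $\mathbf C$. Suppose $u'$ contributes, through a character $\xi'$ of $T$ on the Levi. At each embedding, the weight of $\xi'$ plus $\theta_*$ is then $u'u^{-1}\theta_*$. By (C), the weight of $\xi'$ has sum zero in each block. So the first block of $u'u^{-1}\theta_*$ has the same sum as that of $\theta_*$, and must consist of the $n$ smallest entries. Hence $u'=u$.

By Proposition \ref{prop:ind}, the derived fibre of $\mathbf C$ over weight space has no homology in degrees $<k$. In degree $k$ its homology is dual to the tensor product of $\bV(\pi)$ with a non-zero space on which the Hecke operators and $T$ act. By Nakayama's lemma, this homology is the fibre of $H_k(\mathbf C)$. So $\Hom_{\cT_\Lambda}(H_k(\bH_\partial),x)$ has a non-zero multiple of $\bV(\pi)$ as a direct summand.
\end{proof}

\subsection{The definite unitary group}
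Since $f$ is even, $\bG$ has an inner form $\bG'$ which is compact modulo centre at infinity and satisfies $\bG'(\bA^\infty)\cong\bG(\bA^\infty)$. By a \emph{definite space} we mean
\[
\cS=C^\infty\big(\bG'(\Q)\backslash\bG'(\bA^\infty)/K^p\Z_p^\times,\,E/\co\big)_{\wt{\mathfrak m}},
\]
for any choice of this inner isomorphism. It is an $R[\wt G(\Q_p)]$-module. The next theorem collects known results.

\begin{theorem}\label{thm:unif}
Let $K_Q$ be a compact open subgroup at $Q$. The complexes $\bD_N(\cS^{K_Q})$ and $\bD_N(\cS^{K_Q}[\varpi])$ are concentrated in degree $N-1$. The action of $I_L$ on their cohomology extends to an action of $\Gal_F$, compatible with Hecke operators and change of $K_Q$, in which each $g$ satisfies the polynomial $D(X-g)$.
\end{theorem}
\begin{proof}
Consider the division algebra over $F$ with invariants $\pm1/N$ at $w$, $w^c$, and split elsewhere. As $f$ is even, \cite[Lem.~I.7.1]{HT} attaches to it a unitary similitude group which is quasi-split at all finite places other than $v$, has signature $(1,N-1)$ at one real place, and is definite at the others. Take its Shimura variety with maximal level at $v$. By \cite[Thm.~6.50, Cor.~6.51]{RZ}, over the completed maximal unramified extension of $L$ this variety is
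\[
\big(\Omega_N\times\bG'(\Q)\backslash\bG'(\bA^\infty)/K^p\Z_p^\times K_Q\big)/G_N^0 .
\]
By Lemma \ref{lem:D}(3), our complexes are its localized \'etale cohomology. The concentration is \cite[Thm.~1.4]{Ko}. The last assertion follows from the congruence relation \cite{We} and Chebotarev's theorem, after twisting by the usual character of the similitude factor. This character is unramified at $w$, because the level contains $\Z_p^\times$.

We add a word on normalizations. There are two Drinfeld spaces, of lines and of hyperplanes, and two determinants, $D$ and $D^c$. The automorphism $g\mapsto\overline g$ of $\bG'$ exchanges both pairs, so we may suppose that the space of lines occurs above. It goes with $D$. Indeed, for coefficients of highest weight $\lambda$, its quotients have Hodge-Tate weights $\lambda_i+N-i$ at the distinguished embedding, as in \cite{ACC}.
\end{proof}

\begin{corollary}\label{cor:def}
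The complex $\bH(\cS)$ has homology only in degree $N-1$, where it is a finite free $\Lambda$-module $\bF(\cS)$. At each generic point of the support of $\bF(\cS)$ in $\Spec\cT_\Lambda$, the Galois representation is absolutely irreducible and has only scalar $I_L$-endomorphisms.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{thm:unif} and Nakayama's lemma. Each component of the support therefore has a point $z$ above the trivial character of $T^1$.

By Lemma \ref{lem:D}(4), $z$ comes from an automorphic representation whose component at $v$ is an unramified twist of a generalized Steinberg representation. Being unitary, this component is a twist of $\St$ or a character. In the second case the automorphic representation is one-dimensional by strong approximation, contrary to genericity at $\ell_0$. So $r_z|_{\Gal_L}$ is semistable with monodromy of maximal rank, by \cite{Ca}. Its Frobenius slopes are distinct, so its $I_L$-endomorphisms are scalar. In particular $r_z$ is absolutely irreducible. Both properties pass to the generic point.
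\end{proof}

\subsection{Tate cycles at an auxiliary prime}
By (H1), $F^+$ contains a real quadratic field. Choose $\sigma\in\Gal(F'/F_0)$ which is non-trivial on it. Then all orbits of $\sigma$ on $\Sigma$ have even length.

The dual group is $\widehat\bG=\mathbb G_m\times\GL_N^\Sigma$, with diagonal torus $\widehat T$. The representation $V$ attached to the Shimura datum is a twist of $\bigotimes_\Sigma\wedge^n$ by a character. Let $V^{\rm Tate}$ be the sum of the weight spaces whose average under $\sigma$ is central. It is non-zero: along each orbit, alternate a subset of size $n$ with its complement. Put $m:=\dim V^{\rm Tate}$. There is a character $\omega$ of $\widehat\bG$ such that $V^{\rm Tate}$ is the $\omega$-eigenspace of $\widehat T^\sigma$.

Let $J$ be the ring of conjugation invariant functions on $\widehat\bG\sigma$. Let $\wt V$ and $\wt\omega$ be the vector bundles on $[\widehat\bG\sigma/\widehat\bG]$ defined by $V$ and $\omega$. Let $\gamma\in\End(\wt V)$ be the tautological automorphism, which acts on the fibre at $s$ by $s$.

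\begin{theorem}[Xiao-Zhu, Wu]\label{thm:XZ}
Let $\ell\notin S$ have Frobenius $\sigma$. The ring $\End(\wt V)$ acts on $H^d_c(\Sh_{K,\overline{\mathbb F}_\ell},\Qb(d/2))$, with the following properties.

(1) $J$ acts by the Hecke operators at $\ell$, and $\gamma$ acts by $\Frob_\ell$.

(2) The irreducible components of the basic locus are proper of dimension $d/2$. They form $m$ families, each indexed by $\bG'(\Q)\backslash\bG'(\bA^\infty)/K$, compatibly with the Hecke action away from $\ell$. Let $\mathrm{Gys}_i$ and $\mathrm{Res}_i$ be their cycle class and restriction maps. There are $a_i:\wt\omega\to\wt V$ and $b_i:\wt V\to\wt\omega$, independent of $K_p$, such that $a_ib_j$ acts by $\mathrm{Gys}_i\circ\mathrm{Res}_j$.

(3) Let $e$ be an even multiple of the order of $\sigma$. Then $\det(b_ia_j)\in J$ does not vanish at any $s$ for which $s^e$ is regular semisimple.
\end{theorem}

See \cite[Thm.~1.1.4, \S1.4, \S\S7.3--7.4]{XZ1}. The identification of the action of $J$ is the main theorem of \cite{Wu}. It implies the congruence relation at every good prime: Frobenius satisfies the characteristic polynomial of the Satake parameter on $V$ (\cite[Prop.~6.3.1]{XZ2}, \cite[Cor.~1.2]{Wu}). We identify the cohomology of the special and generic fibres using toroidal compactifications.

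\begin{lemma}\label{lem:tate}
Let $\ell$ and $e$ be as above. There is $\Phi\in J[X]$ with the following properties.

(1) On $\wt H(d/2)$, the operator $\Phi(\Frob_\ell^e)$ is a finite sum of composites $\wt H\to\cS\to\wt H$ of $R[\wt G(\Q_p)]$-linear maps, where $\cS$ is a definite space.

(2) The specialization $\Phi_s$ is non-zero at some eigenvalue of $s^e$ on $V$, whenever the image of $s$ in $\PGL_N^\Sigma\sigma$ avoids the zeros of a certain non-zero invariant function. This function is independent of $\ell$.
\end{lemma}
\begin{proof}
Let $\Delta$ and $(\Delta_{ij})$ be the determinant and the adjugate of $(b_ia_j)$. Put $\varphi:=\sum a_i\Delta_{ij}b_j$. At $s\in\widehat T\sigma$, the maps $a_i$ and $b_j$ are $\widehat T^\sigma$-equivariant. So where $\Delta(s)\neq0$, the operator $\varphi$ is $\Delta(s)$ times the projector onto $V^{\rm Tate}$.

On $V^{\rm Tate}$, the element $s^e$ acts by $\omega(s^e)$. Let $C\in J[X]$ be the characteristic polynomial of $\gamma^e$ divided by $(X-\omega(s^e))^m$. Then
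\[
\Delta\cdot C(\gamma^e)=C(\omega(s^e))\cdot\varphi\quad\text{in }\End(\wt V),
\]
since this holds on a dense set of parameters. Let $\Phi$ be $\Delta C$ times a power of $p$ which clears the denominators.

The maps $\mathrm{Gys}_i$ and $\mathrm{Res}_j$ are defined integrally. As the cycles are proper, $\mathrm{Res}_j$ is defined on cohomology without supports. The displayed identity holds on $H^d_c$ at every level, so it holds on $\wt H$ by Lemma \ref{lem:basic}(1). The maps commute with the Hecke operators away from $\ell$, hence with $R$ by density. This proves (1).

For (2), it is enough that $s^e$ be regular semisimple and that $C(\omega(s^e))\neq0$. These conditions hold generically, and depend only on $s$ modulo the centre.
\end{proof}

Put $\bF:=H_{d+N-1}(\bH)[1/p]$.

\begin{proposition}\label{prop:transfer}
There is an open subset $\mathcal U\subset\Spec\bT[1/p]$, containing every closed point $y$ with $r_y$ full, such that on $\mathcal U$:

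(1) $H_j(\bH)=0$ for $j\neq d+N-1$;

(2) the action of $I_L$ on the sheaf $\bF$ extends to an action of $\Gal_F$ which makes it a Cayley-Hamilton module for $D$.
\end{proposition}
\begin{proof}
Let $y$ be a closed point with $r_y$ full.

(a) The group $\Gal_{F_0}$ and the centre $\bA_{F_0}^{\infty,\times}$ act on $\wt H(d/2)$, hence by functoriality on $H_*(\bH)[1/p]$. This Galois action is auxiliary. It commutes with the action of $\Gal_L$ coming from $\bD_N$. Let $\mathcal A$ be the finite $\bT[1/p]$-algebra of endomorphisms generated by these two groups. Let $\mathcal J\subset\mathcal A$ be the two-sided ideal of elements which are finite sums of composites
\[
H_*(\bH)[1/p]\longrightarrow\bF(\cS)[1/p]\longrightarrow H_*(\bH)[1/p]
\]
of graded $\cT_\Lambda[I_L]$-linear maps, with $\bF(\cS)$ placed in degree $d+N-1$. We show that $\mathcal J$ acts non-trivially on every simple module $W$ over $\mathcal A\otimes_{\bT,y}\Qb$.

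The centre acts on $W$ by a character. By the congruence relation at totally split primes and Chebotarev's theorem, $W$ satisfies the hypothesis of Lemma \ref{lem:eigen} for $r_y$ and some $\chi$. Choose an even multiple $e$ of the order of $\sigma$ such that the conclusion of that lemma applies to $g^e$ for all $g\in\Gal_{F_0}$.

As $r_y$ is full, we can choose $\ell$ with Frobenius $\sigma$ whose Satake parameter $s$ on $W$ satisfies the condition in Lemma \ref{lem:tate}(2). By Lemma \ref{lem:eigen}, the set of eigenvalues of $\Frob_\ell^e$ on $W$ is a scalar multiple of the set of eigenvalues of $s^e$ on $V$. By the congruence relation at $\ell$, the first set is contained in the second. So the two sets are equal, and $\Phi(\Frob_\ell^e)$ is non-zero on $W$. This operator lies in $\mathcal J$ by Lemma \ref{lem:tate}(1) and Corollary \ref{cor:def}.

(b) By (a), $\mathcal J$ is the unit ideal after localization at $y$. So it contains the image of some $t\in\cT_\Lambda$ with $t(y)\neq0$. After inverting $t$, assertion (1) holds. Moreover $\bF[1/t]$ is a $\cT_\Lambda[I_L]$-direct summand of a finite sum $\mathbf M$ of modules $\bF(\cS)[1/pt]$.

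The representation $r_y$ is large, and the dimension of the projective monodromy group can only drop under specialization. So the generic representation is large on every component of the support of $\mathbf M$ through $y$. Multiplying $t$ by another element, we may assume that there are no other components.

Now $\mathbf M$ is $\Lambda$-torsion free, and it has the $\Gal_F$-action of Theorem \ref{thm:unif}. At each geometric generic point, $D$ comes from a representation over the Artinian local ring. Apply Lemma \ref{lem:typic} there, using Corollary \ref{cor:def}. We find that $\mathbf M$ is a Cayley-Hamilton module, and that each $\cT_\Lambda[I_L]$-endomorphism of $\mathbf M$ commutes with $\Gal_F$. Hence the summand $\bF[1/t]$ is $\Gal_F$-stable.

(c) On any open subset of $\Spec\bT[1/pt]$, a Cayley-Hamilton action on $\bF$ extending that of $I_L$ is unique. To see this, apply the last part of Lemma \ref{lem:typic} to the identity map at the generic points. So the actions obtained for the various $y$ glue.
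\end{proof}

\subsection{Local-global compatibility}

\begin{theorem}\label{thm:main}
Under (H1)--(H3), with $p\geq5$, we have $\bV(\pi)\cong\rho_L$.
\end{theorem}
\begin{proof}
Let $x$ and $k$ be as in Lemma \ref{lem:boundary}.

(a) Let $\mathcal B$ be an irreducible component of the complement of $\mathcal U$ which contains $x$. We claim that its image in $\Spec\Lambda[1/p]$ has codimension $\geq h$. This is clear if the image lies in $Y$.

Otherwise, consider the dense open subset of $\mathcal B$ which avoids $Y$ and on which the traces of the elements $g_j$ of Proposition \ref{prop:small} do not vanish. No closed point of it is full. By Proposition \ref{prop:small} and Lemma \ref{lem:basic}(4), the weight map sends its closed points into a countable union of affine subspaces of codimension $\geq h$. By Baire's theorem, an irreducible affinoid is not covered by countably many proper Zariski closed subsets. So a non-empty affinoid open of the rigid space of $\mathcal B$ is sent into one of these subspaces. The weight map has discrete fibres, and the claim follows.

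(b) Let $A$ be the completed local ring of $\Lambda[1/p]$ at the weight of $x$. It is regular. Write $\bH_{?,x}$ for the direct summand of $\bH_?\otimes_\Lambda A$ cut out by $x$. By (a) and Lemma \ref{lem:basic}(3), there is an ideal $\mathfrak b\subset A$ of height $\geq h$ such that, over $U:=\Spec A\setminus V(\mathfrak b)$, the complex $\bH_{\partial,x}$ vanishes and the support of $\bH_x$ maps into $\mathcal U$. By Proposition \ref{prop:transfer},
\[
\bH_{c,x}|_U\cong\bH_x|_U\cong\mathcal F[d+N-1].
\]
Here $\mathcal F$ is a coherent sheaf of Cayley-Hamilton $\Gal_F$-modules, and the action of $\Gal_F$ extends that of $I_L$.

(c) The local cohomology of $A$ along $\mathfrak b$ vanishes in cohomological degrees $<h$. By Lemma \ref{lem:basic}(2), $R\Gamma_{\mathfrak b}(\bH_{c,x})$ therefore lies in homological degrees at most
\[
d+2N-2-h\leq d-2-\delta<k.
\]
Also $H_k(\bH_x)=H_{k+1}(\bH_x)=0$, since $k+1<d$. We obtain isomorphisms
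\[
H_k(\bH_{\partial,x})\cong H_{k+1}(\bH_{c,x})\cong H_{k+1}\big(R\Gamma(U,\bH_{c,x})\big)\cong H^{d+N-2-k}(U,\mathcal F),
\]
equivariant for $\cT_\Lambda$ and $I_L$.

The last module is a Cayley-Hamilton $\Gal_F$-module. Hence the action of $I_L$ on the finite dimensional space $\Hom_{\cT_\Lambda}(H_k(\bH_\partial),x)$ extends to a Cayley-Hamilton action of $\Gal_F$ for $\rho\oplus\rho'$. By Lemma \ref{lem:boundary}, this space has $\bV(\pi)$ as an $I_L$-direct summand. Lemma \ref{lem:extract} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
The functor $\bD_n$ commutes with forming the Koszul complex. By the choice of the Hecke operators, only the $\pi$-parts contribute to $\bV_n^*(\widehat\Pi(\pi))$. By Proposition \ref{prop:V}, the first non-zero term is $\bV(\pi)\otimes(\pi^{\infty,w})^{K^w}$. Apply Theorem \ref{thm:main} and Krull-Schmidt.
\end{proof}

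\end{document}
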